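\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\allowdisplaybreaks

\title[Capelli identities and fermionic entropy]
{Capelli identities and the entropy of fermionic reduced density matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Carlen, Lieb and Reuvers (for $k=2$) and Reuvers (for all $k$) conjectured
that the $k$-particle reduced density matrix of an $N$-fermion state has
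entropy at least $\log\binom Nk$, the value for a Slater determinant.
We prove this for all $k$ as soon as $N$ exceeds an absolute constant, with
equality only for Slater determinants. Thus the conjecture holds for all
but finitely many pairs $(N,k)$.

We also prove the stronger conjecture on the Hilbert--Schmidt norm for
every fixed $k$ and large $N$, and for $k\le4$ and every $N$.
The main tool is a Capelli identity for a see-saw pair acting on two copies
of the fermionic Fock space.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\cH=\C^d$. The exterior algebra
$\Lambda(\cH\otimes\C^2)=\Lambda\cH\otimes\Lambda\cH$
carries a representation $\omega$ of the see-saw pair
\[
\begin{array}{ccc}
\U_2 & & \U_d\times\U_d\\
\cup & \times & \cup\\
\U_1\times\U_1 & & \U_d .
\end{array}
\]
By Howe's theory \cite{Howe}, the $\U_d$-invariants in the enveloping algebra
on the right act by the same operators as the $\U_1\times\U_1$-invariants in
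the enveloping algebra on the left. For the Weil representation, Lee,
Nishiyama and Wachi \cite{LNW} made this principle explicit. Their Capelli
identities transfer certain non-central sums of products of two minors from
one side of a see-saw to the other. The fermionic counterpart of their
Case $\C$ concerns the \emph{Capelli elements}
\begin{equation}\label{eq:C}
C_s=\sum_{|I|=|J|=s}c_I^*c_J\otimes c_J^*c_I ,
\end{equation}
where $c_I$ is a product of annihilation operators. On the $\U_2$ side their
eigenvalues are easy to find, and they do not depend on $d$.

We apply this to a problem about fermions. Let $\psi\in\Lambda^N\cH$ be a unit
vector, $\rho_k$ its $k$-particle reduced density matrix, of trace one, and
$S(\rho)=-\Tr\rho\log\rho$. If $\psi$ is a Slater determinant, that is, a
decomposable vector, then $\rho_k$ is proportional to a projection of rank
$\binom Nk$. The inequalities
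\begin{align}
S(\rho_k)&\ge\log\tbinom Nk,\label{eq:S}\\
\Tr\rho_k^2&\le\tbinom Nk^{-1}\label{eq:HS}
\end{align}
were conjectured for all $\psi$ by Carlen, Lieb and Reuvers
\cite[Conjectures 2.4 and 2.5]{CLR} when $k=2$, and by Reuvers
\cite[Conjecture 5.10]{Reu} in general. The second implies the first, since
$S(\rho)\ge-\log\Tr\rho^2$. Both are unchanged by $k\mapsto N-k$, and for $k=1$
they follow from the Pauli principle. For larger $k$ one cannot argue by
bounding the largest eigenvalue, because Yang's pairing states \cite{Yang}
have eigenvalues far above $\binom Nk^{-1}$.

Christiansen \cite{Chr} proved \eqref{eq:HS} for $k=2$ up to a constant
factor. Visconti \cite{Vis} proved it for each $k$ up to a factor depending on
$k$, which gives $S(\rho_k)\ge k\log N-O_k(1)$. These are the best earlier
bounds known to us that hold in every dimension; see \cite{Lemm} for bounds
depending on $d$. We prove the following, with all constants independent
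of $d$.
\begin{enumerate}
\item[(i)] There is an absolute constant $N_0$ such that \eqref{eq:S} holds
for all $N\ge N_0$ and \emph{all} $1\le k<N$ (Theorem \ref{thm:entropy}).
\item[(ii)] Inequality \eqref{eq:HS} holds for every $k$ when $N\ge N_0(k)$,
and for every $N$ when $k\le4$ (Theorem \ref{thm:HS}).
\item[(iii)] For all $N$ and $k$, inequality \eqref{eq:HS} holds up to the
factor $\sqrt{8k}$, and \eqref{eq:S} holds up to the additive constant $3/5$
(Corollary \ref{cor:two} and Proposition \ref{prop:uniform}).
\end{enumerate}
In (i) and (ii) equality holds only for Slater determinants.
Two things remain open. We have not computed $N_0$, so finitely many pairs
$(N,k)$, all with $5\le k\le N-5$, are left undecided for \eqref{eq:S}.
Also, we do not prove \eqref{eq:HS} uniformly in $k$.

The link with \eqref{eq:C} is that $\binom Nk^2\Tr\rho_k^2$ is the expectation
of $C_k$ in $\psi\otimes\psi$. The Capelli identity then shows that
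\eqref{eq:HS} is true after a binomial average over $k$
(\S\ref{sec:capelli}). The rest of the paper removes the average. For fixed
$k$ we apply the identity to tensors built from $\rho_k$ and $\psi$
(\S\ref{sec:HS}). For large $k$ we use the concavity of the entropy in $k$,
together with a separate argument near Slater determinants
(\S\S\ref{sec:few}--\ref{sec:entropy}).

Several other ideas are borrowed. The eigenvalues of $C_s$ are, up to sign,
those of the Johnson scheme, and \S\ref{sec:HS} is a linear programming bound
in the manner of Delsarte \cite{Del}. The relations of odd degree used there
are a form of Bell's anticommutator argument \cite{Bell}, which also underlies
\cite{Chr}. The operator $Y$ of Lemma \ref{lem:tail} appears in Bravyi's
description of Gaussian states \cite{Bra}. The concavity in $k$ follows from
strong subadditivity \cite{LR} and was used for fermions in \cite{Lemm}.

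\subsection*{Notation}

We write $\Lambda^N=\Lambda^N\cH$ and embed it isometrically in
$\cH^{\otimes N}$. An orthonormal basis $(e_i)$ of $\cH$ gives annihilation
operators $c_i$. For $I=\{i_1<\dots<i_s\}$ put $c_I=c_{i_s}\cdots c_{i_1}$ and
$e_I=c_I^*1$. For any $\psi\in\Lambda^N$, let $\rho_k(\psi)$ be the partial
trace of $|\psi\rangle\langle\psi|$ over the last $n=N-k$ factors, and put
\[
\gamma_k(\psi)=\tbinom Nk\rho_k(\psi),\qquad
y_k(\psi)=\tbinom Nk\Tr\rho_k(\psi)^2 .
\]
The matrix entries of $\gamma_k(\psi)$ are $\langle\psi,c_I^*c_J\psi\rangle$,
and $0\le\gamma_1(\psi)\le\|\psi\|^2$. Inequality \eqref{eq:HS} says that
$y_k\le1$ for unit vectors. We also put
\[
B_l(\eta)=\tbinom Nl\eta^l(1-\eta)^{N-l},\qquad B_l=B_l(k/N),\qquad V=kn/N .
\]
For $1\le k<N$ we have the standard Stirling bounds
\begin{equation}\label{eq:stirling}
(8V)^{-1/2}\le B_k=\max_lB_l\le(2\pi V)^{-1/2}.
\end{equation}

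\section{Capelli identities on the Fock space}\label{sec:capelli}

\subsection{Eigenvalues of the Capelli elements}

Let $c_i,c_i'$ be the annihilation operators of the two copies of $\cH$ in
$\Lambda(\cH\otimes\C^2)$. The subspace $\Lambda^k\otimes\Lambda^{k+m}$ is the
$\GL_2$-weight space of weight $(k,k+m)$. Assume $m\ge0$, and let $W_i$ be its
intersection with the isotypic component of
$\det^{k-i}\otimes\Sym^{m+2i}\C^2$. Then
$\Lambda^k\otimes\Lambda^{k+m}=\bigoplus_{i=0}^kW_i$ is an orthogonal
decomposition.

\begin{thm}\label{thm:capelli}
The element $C_s$ acts on $W_i$ by the scalar $\varphi_s(i;k,m)$ defined by
\begin{equation}\label{eq:phi}
\sum_s\varphi_s(i;k,m)\,t^s=(1+t)^{k-i}\sum_l\binom il\binom{m+i}l(-t)^l .
\end{equation}
\end{thm}

We first expand a product. For later use, we allow each $b_i$ to be either
$c_i$ or $c_i^*$, with the same choice for $b_i'$. Put
\[
G_i(u)=1+u(b_i^*b_i'+b_ib_i'^*)+u^2\,b_i^*b_i\,b_i'^*b_i' .
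\]

\begin{lemma}\label{lem:expand}
With $u_I=\prod_{i\in I}u_i$, we have
\[
\prod_iG_i(u_i)=\sum_{I,J}u_Iu_J\,(b_I^*b_J)(b_I'^*b_J')^* .
\]
\end{lemma}

\begin{proof}
We have $G_i(u)=\sum u^{\deg Z_i}Z_iZ_i'^*$, summed over
$Z_i\in\{1,b_i^*,b_i,b_i^*b_i\}$. Each $Z_iZ_i'^*$ is even, so it commutes with
the operators of all other indices. Hence
$(Z_1Z_1'^*)(Z_2Z_2'^*)=(Z_1Z_2)(Z_1'Z_2')^*$, and likewise for more factors.
Reordering $Z_1\cdots Z_d$ into $b_I^*b_J$ gives the same sign in the primed
and unprimed factors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:capelli}]
Take $b_i=c_i$ and $u_i=u$. Then $\prod_iG_i(u)=\omega(g)$ for
$g=\left(\begin{smallmatrix}1&u\\-u&1\end{smallmatrix}\right)$. By the lemma,
the compression of $\omega(g)$ to the weight space is $\sum_su^{2s}C_s$.
Weights have multiplicity one in an irreducible $\GL_2$-module. So this
compression acts on $W_i$ by $(\det g)^{k-i}$ times the coefficient of
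$z_1^iz_2^{m+i}$ in $(z_1-uz_2)^i(uz_1+z_2)^{m+i}$. This is \eqref{eq:phi} with
$t=u^2$.
\end{proof}

\begin{prop}\label{prop:gauss}
For $\psi\in\Lambda^N$ and $u_i\ge0$, we have
\[
\sum_{I,J}u_Iu_J\,|\langle\psi,b_I^*b_J\psi\rangle|^2
\le\Bigl\langle\psi,\prod_i(1+u_i^2)^{b_i^*b_i/2}\,\psi\Bigr\rangle^2 .
\]
\end{prop}

\begin{proof}
Odd monomials have expectation zero in $\psi$. So the left side is the
expectation of $\prod_iG_i(u_i)$ in $\psi\otimes\psi$. The matrix $g$ above is
$(1+u^2)^{1/2}$ times a rotation. Therefore $G_i(u_i)$ is the product of
$(1+u_i^2)^{(b_i^*b_i+b_i'^*b_i')/2}$ and a unitary operator commuting with it.
The Cauchy--Schwarz inequality gives the result.
\end{proof}

\subsection{Two copies of a state}

For a unit vector $\psi\in\Lambda^N$, the squared norms of the components of
$\psi\otimes\psi$ in $W_0,\dots,W_N$ form a probability distribution. Let $j$ be
a random index with this distribution, and put $X=j(j+1)/N$. We need the
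Legendre polynomials $P_j$ and the Hahn polynomials $Q_j(s)=Q_j(s;0,0,N)$:
\begin{equation}\label{eq:PQ}
\begin{split}
P_j(1-2\eta)&=\sum_l(-1)^l\binom jl\binom{j+l}l\eta^l,\\
Q_j(s)&=\sum_l(-1)^l\binom jl\binom{j+l}l\binom sl\binom Nl^{-1}.
\end{split}
\end{equation}

\begin{cor}\label{cor:two}
Let $\psi$ be a unit vector, $N\ge2$ and $0\le\eta\le1$. Then $y_s=\E\,Q_j(s)$ and
\begin{equation}\label{eq:average}
\sum_sB_s(\eta)\,y_s=\E\,P_j(1-2\eta)\le1 .
\end{equation}
In particular $y_k\le\sqrt{8k}$ for $k\ge1$, $\E X=1-y_1$, and $\E X^2\le10$.
\end{cor}

\begin{proof}
For $k=N$ and $m=0$, the right side of \eqref{eq:phi} is
$(1+t)^NP_i\bigl(\frac{1-t}{1+t}\bigr)$. The expectation of $C_s$ is
$\binom Nsy_s$. Putting $\eta=t/(1+t)$ and using $|P_j|\le1$ on $[-1,1]$, we get
\eqref{eq:average}. Since $\sum_sB_s(\eta)\binom sl=\binom Nl\eta^l$, comparing
coefficients gives $y_s=\E\,Q_j(s)$. The bound on $y_k$ follows from
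\eqref{eq:stirling}. Finally,
\[
y_1=1-\E X,\qquad y_2=1-2\,\E X+\frac{N\,\E X^2-2\,\E X}{2(N-1)} .
\]
The inequalities $y_1\ge0$ and $y_2\le4$ give $\E X^2\le10$.
\end{proof}

\section{The Hilbert--Schmidt norm}\label{sec:HS}

\begin{thm}\label{thm:HS}
For each $k\ge1$ there is $N_0(k)>k$ such that $y_k(\psi)\le1$ for all unit
vectors $\psi\in\Lambda^N$ with $N\ge N_0(k)$. Equality holds only for Slater
determinants. For $k\le4$ one can take $N_0(k)=k+1$.
\end{thm}

Since $y_k=y_{N-k}$, we assume $n=N-k\ge k$ throughout this section.

\subsection{A symmetric array}

Put $A=\gamma_k(\psi)$. For $0\le r\le k$ and $|L|=k-r$, define
\[
\theta_L=\sum_{|R|=r}A\,c_R^*e_L\otimes c_R\psi\ \in\ \Lambda^k\otimes\Lambda^{N-r}.
\]
Let $p_{r,i}\ge0$ be the sum over $L$ of the squared norms of the components of
$\theta_L$ in $W_i$. By Theorem \ref{thm:capelli},
\begin{equation}\label{eq:E}
E_{r,s}:=\sum_{|L|=k-r}\langle\theta_L,C_s\theta_L\rangle
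=\sum_{i=0}^k\varphi_s(i;k,n-r)\,p_{r,i}.
\end{equation}

\begin{lemma}\label{lem:array}
\begin{enumerate}
\item[(i)] $E_{r,s}=E_{s,r}$ for $0\le r,s\le k$.
\item[(ii)] $E_{0,0}=\Tr A^2$ and $p_{k,k}\ge y_kE_{0,0}$.
\item[(iii)] If $p_{0,i}=0$ for all $i\ge1$, then $\psi$ is a Slater determinant.
\item[(iv)] For a Slater determinant, $p_{r,i}=0$ for $i\ne r$, and
$p_{0,0}=p_{k,k}>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Summing over $L$ gives
\[
E_{r,s}=\sum_{\substack{|R|=|R'|=r\\|I|=|J|=s}}
\Tr\bigl(c_R^*c_{R'}\,A\,c_I^*c_J\,A\bigr)\,
\langle\psi,c_{R'}^*c_J^*c_Ic_R\psi\rangle .
\]
Both factors are unchanged when $(R,R')$ and $(I,J)$ are exchanged. This proves
(i) and the formula for $E_{0,0}$.

Let $U=\sum_ic_i^*c_i'$, a root vector of $\GL_2$. Then
$U^r/r!=\sum_{|R|=r}c_R^*c_R'$. The vector $\xi=\sum_{|R|=k}e_R\otimes c_R\psi$
equals $U^k(1\otimes\psi)/k!$, so it lies in $W_k$. It satisfies
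$\|\xi\|^2=\binom Nk$ and $\langle\xi,\theta_\emptyset\rangle=\Tr A^2$. Hence
$p_{k,k}\ge(\Tr A^2)^2/\binom Nk$, which is (ii).

For (iii), choose the basis so that $\gamma_1$ is diagonal, with eigenvalues
$\lambda_i\le1$. The hypothesis gives $E_{0,1}=kE_{0,0}$, that is,
$\sum_i(1-\lambda_i)\Tr(Ac_i^*c_iA)=0$. So $\lambda_i<1$ implies $c_iA=0$, and
hence $\lambda_i=0$. Thus $\gamma_1$ is a projection of rank $N$.

In (iv) let $\psi$ span $\Lambda^NP$, where $P$ is spanned by $N$ basis vectors.
Then $A$ is the projection onto $\Lambda^kP$. A nonzero $\theta_L$ equals
$\pm U^r(e_L\otimes\psi)/r!$ with $e_L\in\Lambda^{k-r}P$. The vector
$e_L\otimes\psi$ has weight $(k-r,N)$ and is killed by $U^*$, so
$\theta_L\in W_r$. Finally $p_{0,0}=p_{k,k}=\binom Nk$.
\end{proof}

\begin{lemma}\label{lem:LP}
Let $(a_{r,s})_{0\le r,s\le k}$ be a real skew-symmetric matrix, let $v>0$, and put
\[
w_{r,i}=v\,\delta_{r,0}+\sum_sa_{r,s}\,\varphi_s(i;k,n-r).
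\]
Suppose that all $w_{r,i}\ge0$, that $w_{k,k}=v$, and that $w_{0,i}>0$ for
$i\ge1$. Then the conclusion of Theorem \ref{thm:HS} holds for $(N,k)$.
\end{lemma}

\begin{proof}
By \eqref{eq:E} and Lemma \ref{lem:array}(i), $\sum w_{r,i}p_{r,i}=vE_{0,0}$.
Now apply parts (ii) and (iii) of that lemma.
\end{proof}

\subsection{Case of large $N$}

Fix $k$, put $\tau=n^{-1/2}$, and let $\tau\to0$. We regard each $E_{r,s}$ as a
linear form in the variables $g_{r,i}=\tau^{r-i}p_{r,i}/i!$, and put
$\widehat E_{r,s}=(-1)^s\tau^{r+s}E_{r,s}$. By \eqref{eq:phi}, the coefficient of
$g_{r,i}$ in $\widehat E_{r,s}$ is
\[
\sum_{l\le\min(i,s)}(-1)^{s-l}\binom{k-i}{s-l}\binom il\frac{i!}{l!}\,
\tau^{i+s-2l}\bigl(1+O(\tau^2)\bigr).
\]
Omitting variables whose indices are out of range, we obtain coefficientwise
\begin{equation}\label{eq:limit}
\widehat E_{r,s}=g_{r,s}+\tau\bigl((s+1)^2g_{r,s+1}-(k-s+1)g_{r,s-1}\bigr)+O(\tau^2).
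\end{equation}
For real parameters $\alpha_q,\beta_q$, consider
\[
\mathcal L=\frac1\tau\sum_{q=0}^{k-1}\alpha_q\sum_{r+s=2q+1}\widehat E_{r,s}
+\sum_{q=1}^{k-1}\beta_q\sum_{r+s=2q}(s-q)\widehat E_{r,s}.
\]
This has the form $\sum a_{r,s}E_{r,s}$ with $(a_{r,s})$ skew-symmetric. Put
$\alpha_{-1}=\alpha_k=\beta_0=\beta_k=0$. By \eqref{eq:limit}, the coefficient of
$g_{r,i}$ in $\mathcal L$ is $\alpha_q/\tau+O(1)$ if $r+i=2q+1$. If $r+i=2q$, it is
\begin{equation}\label{eq:even}
i^2\alpha_{q-1}-(k-i)\alpha_q+(i-q)\beta_q+O(\tau).
\end{equation}

First choose
\[
\alpha_q=q!^2(k-q-1)!,\qquad\beta_q=-2q\alpha_{q-1}-\alpha_q .
\]
For $0<q<k$ we then have $q^2\alpha_{q-1}=(k-q)\alpha_q$, and \eqref{eq:even}
becomes $\alpha_{q-1}(i-q)^2+O(\tau)$. The coefficient of $g_{k,k}$ is
$k!^2+O(\tau)$.

Next keep $\alpha_0$ and the $\beta_q$ fixed, and require the coefficients of
$g_{q,q}$ to vanish exactly for $0<q<k$. This is a linear system for
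$\alpha_1,\dots,\alpha_{k-1}$. Its limit as $\tau\to0$ is triangular and
invertible, and is solved by the values above. For small $\tau$ it therefore
has a solution within $O(\tau)$ of those values. With this solution,
\[
\mathcal L=v\,p_{k,k}-v'p_{0,0}+\sum_{r\ne i}w'_{r,i}\,p_{r,i},
\qquad v>0,\quad w'_{r,i}>0 .
\]
By Lemma \ref{lem:array}(i), $\mathcal L$ vanishes on the array of a Slater
determinant, so Lemma \ref{lem:array}(iv) gives $v'=v$. Lemma \ref{lem:LP} now
proves Theorem \ref{thm:HS} for large $N$.

\subsection{Case $k\le4$}

We give $a_{r,s}$ for $r>s$, followed by the $w_{r,i}$ computed from
\eqref{eq:phi}. In each case $v=w_{k,k}$, and the entries not listed are zero.
The hypotheses of Lemma \ref{lem:LP} hold for all $n\ge k$.

For $k=1$ take $a_{10}=1$. Then $w_{01}=n+2$ and $w_{10}=w_{11}=1$.

For $k=2$ take $a_{10}=n$, $a_{20}=2$, $a_{21}=-1$. Then
\begin{gather*}
w_{01}=(n+2)^2,\quad w_{02}=2w_{12}=n(n+3),\\
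w_{10}=n+1,\quad w_{21}=n,\quad w_{22}=2n+2 .
\end{gather*}

For $k=3$ take $a_{10}=2n^2-n+2$, $a_{20}=3n-2$, $a_{30}=4n-4$, $a_{21}=2-n$,
$a_{31}=-4$, $a_{32}=4$. Then
\begin{gather*}
w_{01}=(n+2)(2n^2+9n-6),\quad w_{02}=\tfrac12n(n+3)(n+14),\\
w_{03}=\tfrac16(n+4)(4n^3+13n^2-23n+42),\quad w_{10}=2n(n+1),\\
w_{12}=\tfrac12(n+3)(n^2+4),\quad w_{13}=\tfrac16(n+4)(5n^2-11n-6),\\
w_{21}=n(n+2),\quad w_{23}=\tfrac13(n+2)(n+4)(2n-3),\\
w_{30}=4(n-1),\quad w_{32}=2(n+1)(n-2),\quad w_{33}=2(n+2)(3n-1).
\end{gather*}

For $k=4$ take
\begin{gather*}
a_{10}=3n^3-3n^2+3n-21,\quad a_{20}=4n^2-12n+20,\quad a_{30}=3n^2-9,\\
a_{40}=24(n-2),\quad a_{21}=-n^2+5n-10,\quad a_{31}=-3(n-3),\\
a_{41}=-6(n-2),\quad a_{32}=2(n-4),\quad a_{42}=12,\quad a_{43}=-18 .
\end{gather*}
Then
\begin{gather*}
w_{01}=3(n+2)(n^3+6n^2-3n-12),\\
w_{02}=(n+3)(n^3+10n^2-19n+20),\\
w_{03}=\tfrac12(n+4)(n^4+7n^3+21n^2-65n-96),\\
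w_{04}=(n+5)(n^4+5n^3+6n^2+20n-240),\\
w_{10}=3(n+1)(n^2-3),\quad w_{12}=\tfrac12(n+3)(n^3+3n^2-6n-22),\\
w_{13}=\tfrac12(n+4)(n^2+14n-39),\\
w_{14}=\tfrac14(n+5)\bigl(n^2(n+7)(n-4)+60n+156\bigr),\\
w_{21}=n(n-1)(n+2),\quad w_{23}=\tfrac13(n+4)(n^3-2n^2+7n+30),\\
w_{24}=\tfrac56(n-4)(n-2)(n+3)(n+5),\quad w_{30}=3(n^2-1),\\
w_{32}=(n+3)(n^2-1),\quad w_{34}=\tfrac34(n+5)(n^3+n^2-10n-12),\\
w_{41}=6(n-2)(n+1),\quad w_{42}=12(n-1),\\
w_{43}=3n(n-4)(n+1),\quad w_{44}=12(n+1)(n^2+n-4).
\end{gather*}
This completes the proof of Theorem \ref{thm:HS}.

\section{States with few excitations}\label{sec:few}

Let $P\subset\cH$ be a subspace of dimension $N$, and choose the basis adapted
to $P\oplus P^\perp$. Let $M=\sum_{e_i\in P^\perp}c_i^*c_i$ be the number of
particles outside $P$. We bound $y_k$, uniformly in $k$, for states on which
$M/N$ is small.

\begin{prop}\label{prop:few}
There is an absolute constant $\eps\in(0,1/32]$ with the following property.
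Let $N\ge8$ and $1\le k\le N/2$, and let $\chi\in\Lambda^N$ be a unit vector in
the spectral subspace $M\le\eps N$. Then
\[
y_k(\chi)\le\frac56+\frac{y_1(\chi)}6+\frac{\langle\chi,M\chi\rangle}{100N}.
\]
\end{prop}

We need two lemmas. The first uses a discrete form of Sonin's method; see
\cite{Zar} for related bounds.

\begin{lemma}\label{lem:hahn}
Let $N\ge8$, $1\le k\le N/2$, $0\le j\le N$ and $X=j(j+1)/N$. Then
$|Q_j(k)|\le1-X/6$ if $X\le1$, and $|Q_j(k)|\le e^{6X}$ if $X>1$.
\end{lemma}

\begin{proof}
We may assume $x=j(j+1)>0$. Put $q_s=Q_j(s)$, $d_s=s(N+1-s)$,
$v_s=d_s(q_s-q_{s-1})$ and $v_0=0$. The difference equation of the Hahn
polynomials \cite[\S9.5]{KLS} reads $v_{s+1}=v_s-xq_s$. Put
\[
z_s=\tfrac12(v_s+v_{s+1}),\qquad\kappa_s=x(d_s-x/4).
\]
Then $z_s=v_s-xq_s/2$ and $z_{s-1}=v_s+xq_{s-1}/2$, which gives
$z_s^2-z_{s-1}^2=-\kappa_s(q_s^2-q_{s-1}^2)$. So whenever $\kappa_s>0$,
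\[
R_s:=q_s^2+z_s^2/\kappa_s=q_{s-1}^2+z_{s-1}^2/\kappa_s .
\]
Since $\kappa_s$ increases for $s\le N/2$, the sequence $R_s$ is nonincreasing
in this range once $\kappa_s$ is positive.

Let $X\le1$. We have $q_1=1-X$, $z_1=-x(3-X)/2$ and $\kappa_2\ge xN(7-X)/4$.
Hence, for $k\ge2$,
\[
q_k^2\le R_2\le(1-X)^2+X\frac{(3-X)^2}{7-X}
\le(1-X)^2+X\Bigl(\frac53-X\Bigr)=1-\frac X3 .
\]
This proves the first bound.

Let $X>1$ and $s_0=\lceil X\rceil\le2X$. By \eqref{eq:PQ}, for $s\le s_0$ we have
\[
|q_s|\le\sum_l(sX)^l/l!^2\le e^{2\sqrt{sX}}\le e^{3X}.
\]
If $k>s_0$, then $x/2\le d_{s_0}\le2x$. So $\kappa_{s_0}\ge x^2/4$ and
$|z_{s_0}|\le\frac92xe^{3X}$. Thus $q_k^2\le R_{s_0}\le82e^{6X}\le e^{12X}$.
\end{proof}

\begin{lemma}\label{lem:tail}
Let $\chi\in\Lambda^N$ be a unit vector and $j$ its random index. For $t\ge0$,
\[
\E\,P_j(\cosh t)\le\langle\chi,(\cosh t)^M\chi\rangle^2 .
\]
\end{lemma}

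\begin{proof}
The operator $Y=\sqrt{-1}\sum_i(b_i^*b_i'+b_ib_i'^*)$ is the same for all
choices $b_i\in\{c_i,c_i^*\}$. Put $a=\cosh(t/2)$, $u=\tanh(t/2)$ and
$\cN=\sum_ib_i^*b_i$. Checking one index at a time gives
\[
e^{tY/2}=a^{\cN+\cN'}\prod_iG_i(\sqrt{-1}\,u).
\]
With $b_i=c_i$, Theorem \ref{thm:capelli} shows that the expectation of this
operator in $\chi\otimes\chi$ is $\E\,P_j(\cosh t)$.

Now take $b_i=c_i^*$ on $P$ and $b_i=c_i$ on $P^\perp$, so that $\cN=2M$ on
$\Lambda^N$. The operator $\cN+\cN'$ commutes with each $G_i$. So the same
expectation equals that of $\prod_iG_i(\sqrt{-1}\,u)$ in $a^M\chi\otimes a^M\chi$.
Take absolute values of the terms in Lemma \ref{lem:expand} and apply
Proposition \ref{prop:gauss} to $a^M\chi$. Since $a^2(1+u^2)=\cosh t$, the lemma
follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:few}]
Put $\delta=\langle\chi,M\chi\rangle/N$. By Lemma \ref{lem:tail}, the bound
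$\cosh t\le e^{t^2/2}$ and convexity,
\[
\E\,P_j(\cosh t)\le\langle\chi,e^{t^2M}\chi\rangle
\le1+\frac\delta\eps\,e^{\eps Nt^2}.
\]
We have $P_j(\cosh t)\ge1$. Laplace's integral, restricted to $[0,\pi/3]$, also gives
\[
P_j(\cosh t)=\frac1\pi\int_0^\pi(\cosh t+\sinh t\cos\phi)^j\,d\phi
\ge\frac13e^{jt/2}.
\]
Let $u\ge1$. The event $X\ge u$ implies $j\ge J:=\sqrt{uN/2}$. Apply Markov's
inequality to $P_j(\cosh t)-1$ with $t=J/(4\eps N)$. As
$e^{Jt/2}=e^{u/(16\eps)}>6$, we obtain
\[
\Pr(X\ge u)\le\frac{6\delta}\eps\,e^{-u/(32\eps)}.
\]
By Corollary \ref{cor:two} and Lemma \ref{lem:hahn},
\[
y_k\le1-\frac{\E X}6+2\sum_{u=1}^\infty e^{6(u+1)}\Pr(X\ge u).
\]
Here $\E X=1-y_1$, and the last term is at most $\delta/100$ if $\eps$ is a
sufficiently small absolute constant.
\end{proof}

\section{The entropy}\label{sec:entropy}

\begin{thm}\label{thm:entropy}
There is an absolute constant $N_0$ with the following property. Let
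$N\ge N_0$ and $1\le k<N$, and let $\rho$ be any density matrix on $\Lambda^N$.
Then its $k$-particle reduced density matrix satisfies
\[
S(\rho_k)\ge\log\binom Nk .
\]
Equality holds if and only if $\rho$ is the projection onto a Slater determinant.
\end{thm}

For a density matrix $\sigma$ on $k$ particles, write
$D(\sigma)=S(\sigma)-\log\binom Nk$. Given a unit vector $\psi\in\Lambda^N$, let
$\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $\gamma_1(\psi)$. From now
on $P$ is spanned by eigenvectors for the first $N$ of them. We measure the
distance of $\psi$ from the Slater determinants by
\[
\delta=\frac{\langle\psi,M\psi\rangle}N
=\frac1N\sum_{i>N}\lambda_i=\frac1N\sum_{i\le N}(1-\lambda_i).
\]
It vanishes exactly for Slater determinants. Moreover,
\begin{equation}\label{eq:delta}
1-y_1=\frac1N\sum_i\lambda_i(1-\lambda_i)
\ge\lambda_N\delta+(1-\lambda_N)\delta=\delta .
\end{equation}

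\subsection{Averaging over the number of particles}

Let $\sigma_l$ be the $l$-particle marginals of a permutation invariant state.
Strong subadditivity \cite{LR} gives
$S(\sigma_{l-1})+S(\sigma_{l+1})\le2S(\sigma_l)$, so $S(\sigma_l)$ is concave
in $l$. We first record a consequence for all $N$.

\begin{prop}\label{prop:uniform}
For every unit vector $\psi\in\Lambda^N$ and $1\le k<N$, we have $D(\rho_k)\ge-3/5$.
\end{prop}

\begin{proof}
By concavity and \eqref{eq:average},
\[
S(\rho_k)\ge\sum_lB_lS(\rho_l)\ge\sum_lB_l\Bigl(\log\binom Nl-\log y_l\Bigr)
\ge\sum_lB_l\log\binom Nl .
\]
As $\log B_l-\log\binom Nl$ is affine in $l$, this says
$D(\rho_k)\ge\sum_lB_l\log B_l-\log B_k$. An integer random variable of variance
$V$ has entropy at most $\frac12\log(2\pi e(V+\frac1{12}))$. Using
\eqref{eq:stirling} and $V\ge\frac12$, we get
$D(\rho_k)\ge-\frac12-\frac12\log\frac76>-\frac35$.
\end{proof}

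To reduce the loss, we average over a shorter interval. For $0<a\le1$, let
$I_a$ be the set of integers $l$ with $|l-k|\le a\sqrt V$.

\begin{lemma}\label{lem:window}
Let $\sigma_l$ be the marginals of a permutation invariant state on at least
$\max I_a$ particles, and put $z_l=\binom Nl\Tr\sigma_l^2$. For fixed $a$ and
$V\to\infty$,
\[
D(\sigma_k)\ge-\log\frac{\sum_{l\in I_a}B_lz_l}{\sum_{l\in I_a}B_l}-a^2-o(1).
\]
The error term does not depend on the state.
\end{lemma}

\begin{proof}
Let $\beta=\min_{l\in I_a}B_l/B_k$. The local de Moivre--Laplace theorem gives
$\beta\to e^{-a^2/2}$. A bar denotes the uniform average over $I_a$, which is
symmetric about $k$. By concavity,
\[
D(\sigma_k)\ge\overline{\log(B_l/B_k)}-\overline{\log z_l}
\ge\log\beta-\log\overline{z_l}.
\]
Since $\beta B_k\le B_l\le B_k$ on $I_a$, we have
$\overline{z_l}\le\beta^{-1}\sum_{I_a}B_lz_l/\sum_{I_a}B_l$.
\end{proof}

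\subsection{Case of large $\delta$}

\begin{prop}\label{prop:far}
For every $\delta_0>0$ there is $k_1$ such that $D(\rho_k(\psi))>0$ whenever
$k_1\le k\le N/2$ and $\delta\ge\delta_0$.
\end{prop}

\begin{proof}
Suppose there is a sequence of counterexamples with $k\to\infty$, so that
$V\to\infty$. For real $\tau$, define $\vartheta_\tau\in(0,\pi)$ by
$\tan^2(\vartheta_\tau/2)=e^{\tau/\sqrt V}k/n$. Put
$\kappa(\tau)=\E\,P_j(\cos\vartheta_\tau)$. Then \eqref{eq:average} can be written
\begin{equation}\label{eq:mgf}
\sum_lB_ly_l\,e^{\tau(l-k)/\sqrt V}=\kappa(\tau)\sum_lB_l\,e^{\tau(l-k)/\sqrt V}.
\end{equation}
Passing to a subsequence, assume $\kappa(0)\to\kappa\in[0,1]$. We use Bernstein's
inequalities \cite[Theorems 7.3.3 and 1.22.1]{Sze}
\begin{equation}\label{eq:bern}
|P_j(\cos\vartheta)|\le(j\sin\vartheta)^{-1/2},\qquad
\Bigl|\frac d{d\vartheta}P_j(\cos\vartheta)\Bigr|\le j .
\end{equation}

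First we show $\kappa<1$. We have $\E X\ge\delta_0$ by \eqref{eq:delta}, and
$\E X^2\le10$. The Paley--Zygmund inequality gives
$\Pr(X\ge\delta_0/2)\ge\delta_0^2/40$. Since $\sin\vartheta_0=2\sqrt{V/N}$, on this
event $j\sin\vartheta_0\ge\sqrt{\delta_0V}\to\infty$. Hence
$\kappa\le1-\delta_0^2/40$.

Next we show $\kappa(\tau)\to\kappa$ for each fixed $\tau$. We have
$\vartheta_0\le\pi/2$ and $\vartheta_\tau/\varthe0\to1$. Fix $R>0$. If
$j\vartheta_0\le R$, the second inequality in \eqref{eq:bern} bounds
$|P_j(\cos\vartheta_\tau)-P_j(\cos\vartheta_0)|$ by
$R\,|\vartheta_\tau/\vartheta_0-1|$. If $j\vartheta_0>R$, the first inequality
bounds it by $O(R^{-1/2})$. So the difference tends to zero uniformly in $j$.

The right side of \eqref{eq:mgf} therefore tends to $\kappa e^{\tau^2/2}$.
Consider the positive measure with mass $B_ly_l$ at $(l-k)/\sqrt V$. By the
continuity theorem for moment generating functions, it converges weakly to
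$\kappa$ times the standard Gaussian measure; this is trivial if $\kappa=0$.
Hence $\sum_{I_a}B_ly_l/\sum_{I_a}B_l\to\kappa$ for each $a$. Choose $a$ with
$\kappa e^{a^2}<1$. Lemma \ref{lem:window} gives $\liminf D(\rho_k)>0$, a
contradiction.
\end{proof}

\subsection{Case of small $\delta$}

\begin{prop}\label{prop:near}
There are absolute constants $\delta_0>0$ and $k_2$ such that
$D(\rho_k(\psi))>0$ whenever $k_2\le k\le N/2$ and $0<\delta\le\delta_0$.
\end{prop}

Proposition \ref{prop:few} does not apply directly, because $\psi$ may have a
small component on which $M$ is large. We separate this component by a
measurement on particles far from the first $k$.

Take $\eps$ from Proposition \ref{prop:few}, and put $h=\eps N/20$ and
$L=\lfloor N/4\rfloor$. In this subsection we assume $0<\delta\le\eps/40$, and
that $k\le N/2$ exceeds a sufficiently large absolute constant.

On $\cH^{\otimes N}$, let $Z$ count the particles outside $P$ among the last $L$
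factors. Let $F$ be the projection onto $Z\ge h$. With $\Tr'$ denoting the trace
over the last $n$ factors, define
\[
f=\|F\psi\|^2,\qquad(1-f)\sigma'=\Tr'(1-F)|\psi\rangle\langle\psi|,\qquad
f\sigma''=\Tr'F|\psi\rangle\langle\psi| .
\]
Then $\rho_k=(1-f)\sigma'+f\sigma''$. If $f=0$, all terms involving $\sigma''$ are
omitted.

Testing each particle of $\psi$ for membership of $P$ gives an exchangeable
sequence of outcomes. For this sequence put
\begin{gather*}
\mu=\Pr(M>\eps N),\qquad\nu=\Pr(M\ge h),\\
g=\Pr(Z\ge h\text{ and the first particle is outside }P).
\end{gather*}
By Markov's inequality, $f\le\nu\le20\delta/\eps\le\frac12$.

We use Hoeffding's bounds for sampling without replacement
\cite[Theorems 1 and 4]{Hoe}. Choose $m$ of the last $N'$ positions uniformly at
random, where $L\le N'\le N$, and let $Z$ be the number falling among the last
$L$. Then $\E\,2^{-Z}\le(1-L/(2N'))^m$. Since $L\ge N/5$, we get
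\begin{equation}\label{eq:sample}
\Pr(Z<h)\le2^h\theta^m,\qquad\theta=9/10 .
\end{equation}
If $N'=N$, we also have $\Pr(Z>m/2)\le e^{-m/8}$.

\begin{lemma}\label{lem:prob}
We have $\mu\le2f$ and $g\ge\frac\eps{20}(f-e^{-h/8}\nu)$.
\end{lemma}

\begin{proof}
For $m>\eps N$ the bound \eqref{eq:sample} is at most $\frac12$, which proves the
first claim. The event $h\le Z\le M/2$ has probability at least $f-e^{-h/8}\nu$.
On this event, at least $h$ of the first $N-L$ particles are outside $P$. By
symmetry, the first particle is one of them with conditional probability at
least $h/N$.
\end{proof}

\begin{lemma}\label{lem:second}
If $f>0$, then $D(\sigma'')\ge-2\log(\nu/f)-2$.
\end{lemma}

\begin{proof}
The unit vector $f^{-1/2}F\psi$ is antisymmetric in the first $N-L$ particles, and
$N-L\ge\max I_1$. Let $\sigma_l$ be its marginals there, so that
$\sigma_k=\sigma''$. Let $\psi_*$ be the component of $\psi$ with $M\ge h$. Since
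$F\psi=F\psi_*$, we have $0\le f\sigma_l\le\rho_l(\psi_*)$, and so
$z_l\le y_l(\psi_*)/f^2$. By \eqref{eq:average}, $\sum_lB_ly_l(\psi_*)\le\nu^2$.
Apply Lemma \ref{lem:window} with $a=1$, noting that $\sum_{I_1}B_l>\frac12$ for
large $k$.
\end{proof}

\begin{lemma}\label{lem:first}
Put $\Phi=\binom Nk\Tr\bigl((1-f)\sigma'\bigr)^2$. Then $\Phi\le1-\delta/7+3f$.
\end{lemma}

\begin{proof}
Write $\psi=\psi_0+\psi_1+\psi_2$, with components in $M=0$, in $0<M\le\eps N$ and
in $M>\eps N$ respectively. Put $\chi=\psi_0+\psi_1$. Both $\|\psi_1\|^2$ and
$\|\psi_2\|^2=\mu$ are at most $N\delta$.

\emph{Step 1: a bound for $y_k(\chi)$.}
We have $\gamma_1(\psi)=\gamma_1(\chi)+\gamma_1(\psi_2)+\Gamma+\Gamma^*$, where
$\Gamma$ has entries $\langle c_i\psi_2,c_j\chi\rangle$. These entries vanish unless
$e_i\in P^\perp$ and $e_j\in P$. So the two diagonal blocks of $\gamma_1(\chi)$ lie
between $0$ and the corresponding blocks of $\gamma_1(\psi)$.

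Since $\gamma_1(\chi)\le1$, we have $\|\Gamma\|_2^2\le\sum_i\|c_i\psi_2\|^2=N\mu$.
Also $\|\gamma_1(\psi_2)\|_2^2\le N\mu$. As $\gamma_1(\psi)$ is block diagonal, each
off-diagonal block of $\gamma_1(\chi)$ has Hilbert--Schmidt norm at most
$2\sqrt{N\mu}$. With \eqref{eq:delta} we obtain
$y_1(\chi)\le y_1(\psi)+8\mu\le1-\delta+8\mu$. Apply Proposition \ref{prop:few} to
$\chi/\|\chi\|$ and multiply by $\|\chi\|^4\le1$. This gives
\begin{equation}\label{eq:step1}
y_k(\chi)\le1-\frac\delta6+\frac\delta{100}+\frac43\mu .
\end{equation}

\emph{Step 2: the projection $1-F$ almost removes $\psi_2$.}
For $\phi\in\Lambda^N$, regard
\[
T(\phi)=\tbinom Nk^{1/4}(1-F)\phi\in\cH^{\otimes k}\otimes\cH^{\otimes n}
\]
as a matrix. Let $\|\cdot\|_4$ be the Schatten norm. Then $\Phi=\|T(\psi)\|_4^4$, and
by Corollary \ref{cor:two},
\begin{equation}\label{eq:crude}
\|T(\phi)\|_4^4\le y_k(\phi)\le\sqrt{8k}\,\|\phi\|^4 .
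\end{equation}
Write $M=M'+M''$, where $M'$ counts among the first $k$ particles and $M''$ among
the last $n$. Averaging $1-F$ over permutations of the last $n$ particles and
using \eqref{eq:sample}, we get
\[
\Tr'(1-F)|\psi_2\rangle\langle\psi_2|
\le2^h\Tr'\theta^{M''}|\psi_2\rangle\langle\psi_2|
=2^h\,\theta^{-M'/2}\rho_k(\theta^{M/2}\psi_2)\,\theta^{-M'/2}.
\]
Put $t=k/n\le1$. Apply Proposition \ref{prop:gauss} to $\theta^{M/2}\psi_2$, with
$b_i=c_i$, with $u_i=\sqrt t$ on $P$, and with $u_i=\sqrt t/\theta$ on $P^\perp$.
Keep only the terms with $|I|=|J|=k$. Since $B_k=\binom Nkt^k(1+t)^{-N}$, the
result is
\[
\|T(\psi_2)\|_4^4\le\frac{4^h}{B_k}
\Bigl\langle\psi_2,\Bigl(\frac{\theta^2+t}{1+t}\Bigr)^{M/2}\psi_2\Bigr\rangle^2 .
\]
Now $(\theta^2+t)/(1+t)\le0.905<e^{-1/11}$ and $4^he^{-\eps N/11}\le e^{-\eps N/50}$.
Therefore
\begin{equation}\label{eq:tiny}
\|T(\psi_2)\|_4^4\le\sqrt{8k}\,e^{-\eps N/50}\mu^2 .
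\end{equation}

\emph{Step 3: expansion of $\Phi$.}
Put $T_i=T(\psi_i)$, and expand $\Phi=\|T_0+T_1+T_2\|_4^4$ into $81$ traces. Those
not containing $T_2$ add up to $\|T(\chi)\|_4^4\le y_k(\chi)$.

The vector $\psi_0$ is a multiple of a Slater determinant and $F\psi_0=0$. So
$T_0$ is a multiple of a partial isometry, and $\Tr T_0^*T_2=0$. Hence the traces
with one factor $T_2$ and three factors $T_0$ vanish.

Every other trace contains a factor $T_2$ and a second factor $T_1$ or $T_2$. By
H\"older's inequality, \eqref{eq:crude} and \eqref{eq:tiny},
\[
\Phi\le y_k(\chi)+81\sqrt{8k}\,Ne^{-\eps N/200}\,\delta .
\]
The coefficient of $\delta$ tends to zero as $N\to\infty$. The lemma follows from
\eqref{eq:step1} and $\mu\le2f$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:near}]
In terms of the relative entropy $S(\cdot\,\|\,\cdot)$,
\[
D(\rho_k)=(1-f)D(\sigma')+fD(\sigma'')
+(1-f)S(\sigma'\|\rho_k)+fS(\sigma''\|\rho_k).
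\]
The first particle is outside $P$ with probability $\delta$ in the state $\rho_k$,
and with probability $g/f$ in the state $\sigma''$. Relative entropy does not
increase under this measurement, so
\[
fS(\sigma''\|\rho_k)\ge g\log(1/\delta)-f\log2 .
\]
Also $D(\sigma')\ge-\log\Phi+2\log(1-f)$. Lemma \ref{lem:first} and $f\le\frac12$
then give $(1-f)D(\sigma')\ge\delta/14-5f$.

Put $b=20/\eps$ and $x=f/\delta\in[0,b]$. Adding the bound of Lemma
\ref{lem:second} and using $\nu\le b\delta$, we obtain
\[
\frac{D(\rho_k)}\delta\ge\frac1{14}-\ell(x)+\frac g\delta\log\frac1\delta,
\qquad\ell(x)=8x+2x\log\frac bx .
\]
The function $\ell$ is continuous on $[0,b]$, with $\ell(0)=0$. Choose $x_0>0$ so
that $\ell<\frac1{14}$ on $[0,x_0]$. If $x\le x_0$, we are done.

If $x>x_0$ and $N$ is so large that $be^{-h/8}\le x_0/2$, Lemma \ref{lem:prob} gives
$g/\delta\ge\eps x_0/40$. It now suffices to choose $\delta_0\le\eps/40$ with
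$(\eps x_0/40)\log(1/\delta_0)\ge\max_{[0,b]}\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:entropy}}

Take $\delta_0$ and $k_2$ from Proposition \ref{prop:near}, and then $k_1$ from
Proposition \ref{prop:far}. Put
\[
k_0=\max(k_1,k_2),\qquad N_0=\max_{1\le k\le k_0}N_0(k).
\]
Let $N\ge N_0$, and let $\psi$ be a unit vector which is not a Slater determinant.
Since $S(\rho_k)=S(\rho_{N-k})$, we may assume $k\le N/2$. If $k\ge k_0$, one of the
two propositions gives $D(\rho_k)>0$. If $k<k_0$, Theorem \ref{thm:HS} gives
$D(\rho_k)\ge-\log y_k>0$.

For mixed states the inequality follows from the concavity of $S$. If equality
holds, every pure state in the spectral decomposition of $\rho$ is a Slater
determinant. By strict concavity, these determinants have the same $k$-particle
density matrix. Hence they coincide up to phase, and $\rho$ is pure. \qed

\end{document}
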